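\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd}
\usepackage[margin=30mm]{geometry}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\bG{\mathbb{G}}
\newcommand\bD{\mathbb{D}}
\newcommand\sO{\mathscr{O}}
\newcommand\sA{\mathscr{A}}
\newcommand\sD{\mathscr{D}}
\newcommand\sE{\mathscr{E}}
\newcommand\sQ{\mathscr{Q}}
\newcommand\sV{\mathscr{V}}
\newcommand\sW{\mathscr{W}}
\newcommand\cL{\mathcal{L}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\bs{\mathbf{s}}
\newcommand\bw{\mathbf{w}}
\newcommand\ten{\otimes}
\newcommand\pd{\partial}
\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\brh{\llbracket\hbar\rrbracket}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}
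\DeclareMathOperator\Fr{Fr}
\DeclareMathOperator\dlog{dlog}
\DeclareMathOperator\Div{Div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that a smooth symplectic scheme whose form comes from $K_2$ has a canonical algebroid quantisation over the Habiro ring, at all roots of unity of odd order. The base is a ring of algebraic integers with $30$ and the discriminant inverted. At a root of unity of order $m$, a quantum Frobenius map identifies the centre with the structure sheaf, and away from $m$ the quantisation is Azumaya, with Brauer class the norm residue symbol. Its expansion at $q=1$ is a deformation quantisation with constant characteristic class. Thus the behaviour of quantum tori, cluster varieties and skein algebras at roots of unity extends to all $K_2$-symplectic varieties, with no need for Darboux charts or a presentation. The proof quantises formal $K_2$-Lagrangians in tori, and obtains the algebroid from idempotent Lagrangian correspondences.
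\end{abstract}

\title[Quantisation over the Habiro ring]{Quantisation of $K_2$-symplectic varieties\\ over the Habiro ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

In characteristic $0$, a symplectic structure has a preferred deformation quantisation. For manifolds and smooth varieties this comes from \cite{Fed,Del95,Kon01,PS,BK04}. Pridham \cite{Pri} extended it to derived Artin stacks, where the preferred quantisation $\Delta$ is the self-dual one whose class $\hbar^2\pd\Delta/\pd\hbar$ is constant. All these quantisations are formal in $\hbar$, and their construction introduces denominators.

The motivating examples have much more structure. Tori, cluster varieties and character varieties have integral quantisations in the variable $q=e^{\hbar}$, so $q$ can be specialised to a root of unity. The classical variety then reappears in the centre through a quantum Frobenius map, and the quantisation becomes generically Azumaya \cite{FG,BW,GJS}. In each case this is derived from generators and relations. The geometric feature shared by these examples is that the symplectic form is $\dlog$ of a class in $K_2$. We prove that such a class is enough to produce an integral $q$-quantisation with a quantum Frobenius.

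The coefficients lie in the Habiro ring \cite{Hab}, whose elements are integral Taylor expansions at all roots of unity, tied together by $p$-adic re-expansion. We use its factor
\[
H=\varprojlim_{N\text{ odd},\,k}\Z[1/30][q]/(q^N-1)^k.
\]
Let $O$ be a domain \'etale over $\Z[1/30]$, and let $X$ be smooth and separated over $O$, with geometrically integral fibres of dimension $2n$. Take $\kappa\in \mathrm{H}^0(X,\mathcal{K}_2)$ with $\omega=\dlog\kappa$ non-degenerate. Theorem \ref{mainthm} associates to $(X,\kappa)$ a flat algebroid $\sQ$ over $H$, deforming $\sO_X$ in the direction of $\omega^{-1}$. For every odd $m$, writing $\Phi_m$ for the cyclotomic polynomial, there is an isomorphism
\[
\Fr_m\colon \sO_X[\zeta_m]\xrightarrow{\ \sim\ }\mathrm{Centre}(\sQ/\Phi_m),
\qquad \Fr_{pm}(f)\equiv\Fr_m(f)^p \bmod (p,\Phi_m).
\]
The algebroid $\sQ/\Phi_m$ is locally free of rank $m^{2n}$ over its centre, including at the primes dividing $m$. Away from those primes it is Azumaya, and its Brauer class is the norm residue symbol of $\kappa$. Proposition \ref{lagprop} gives modules on $K_2$-Lagrangians in $X$. Proposition \ref{periodprop} shows that the expansion at $q=1$ satisfies the analytic form of Pridham's constancy condition.

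The idea that $K_2$ governs $q$-quantisation is found in \cite{FG}, \cite[\S 6]{Kon09} and \cite{GS}. The closest general results we know concern an additive parameter in characteristic $p$: the Frobenius-constant quantisations of \cite{BK04}, and their canonical categorical form in \cite{BKTV}. A canonical quantisation over the integers, due to Travkin, was announced in \cite{Vol}; we know of no written account, and the announcement does not mention roots of unity. The Frobenius-twisted Habiro rings we use are those of Garoufalidis--Scholze--Wheeler--Zagier \cite{GSWZ} and Wagner \cite{Wag}. In \cite{GSWZ}, Gaussian integrals of quantum dilogarithms give sections of line bundles on the Habiro ring of a number field, which we regard as the zero-dimensional model for our Lagrangian modules.

Formal geometry in characteristic $0$ says nothing about gluing different roots of unity, so we proceed differently. Writing $\kappa$ locally as a sum of symbols embeds an open set $U\subset X$ in a symplectic torus $T$, usually of much larger dimension. We thicken $U$ to two transverse formal coisotropic subschemes $C,C'$ of $T$, each with reduction $U$. The correspondence $C\times_UC'$ is Lagrangian and idempotent. A bimodule quantising it is therefore a non-unital algebra, and $\sQ$ consists of corners of that algebra. This is an algebraic counterpart of the use of Toeplitz projectors in \cite{BG}.

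The main work is to quantise formal Lagrangians in tori on which the symbol vanishes (Theorem \ref{existthm}). Matsumoto's relations express such a Lagrangian, to any finite order, as a reduction of copies of the curve $x+y=1$, which is quantised by the quantum dilogarithm; the use of such reductions follows Dimofte \cite{Dim}. A divisibility argument involving all roots of unity at once (Lemma \ref{cartier}) makes the approximations converge. The same argument, with a monodromy condition and Katz's regularity theorem, shows that the resulting modules are unique up to constant line bundles (Proposition \ref{uniqueprop}). This allows us to glue.

The material is arranged in three sections.

In \S\ref{torisn} we complete quantum tori along subschemes, introduce simple modules and their reductions, and define the monodromy condition. In \S\ref{lagsn} we prove uniqueness and existence for modules on $K_2$-Lagrangians. In \S\ref{globalsn} we construct the algebroid and compare it with formal quantisations. We treat only smooth schemes and roots of unity of odd order.

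\tableofcontents

\section{Quantum tori over the Habiro ring}\label{torisn}

\subsection{Habiro thickenings}

Write $\Z'=\Z[1/30]$. Schemes, products and differentials are taken over $\Z'$ unless another base is given. The letter $m$ denotes an odd positive integer, and $R[\zeta_m]$ means $R[q]/\Phi_m$.

A \emph{level} is an ideal $J=((q^N-1)^k)$ with $N$ odd. We put $H_J=\Z'[q]/J$, so $H=\varprojlim H_J$. Cyclotomic polynomials of even index are units of $H$. There is a unique $q^{1/2}\in H$ whose values at roots of unity have odd order.

\begin{definition}
A \emph{flat system} is a family $M=(M_J)$ of flat $H_J$-modules, or sheaves of such, with compatible isomorphisms $M_{J'}/J\cong M_J$ for $J'\subset J$. Constructions with flat systems are made level by level.
\end{definition}

Since $H_J$ is a successive extension of the modules $\Z'[\zeta_m]$, a map of flat systems is an isomorphism if it is so modulo each $\Phi_m$. We refer to this argument as d\'evissage. Flatness also shows that cyclotomic polynomials are non-zero-divisors on $\varprojlim M_J$, that this limit reduces to $M_J$ modulo $J$, and that an element divisible by powers of several distinct $\Phi_m$ is divisible by their product.

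Let $S=\Spec\Z'[L]$ be a torus, with characters $\chi^a$ for $a\in L$. We use bold letters $\bx^a$ for the corresponding monomials in $H_J[L]$. Given an \'etale $\Z'[L]$-algebra $R$, there is an \'etale $H_J[L]$-algebra $H_J(R)$ with
\[
H_J(R)/\Phi_m=R\ten_{\Z'[L]}\Z'[\zeta_m][L],\qquad \chi^a\mapsto\bx^{ma},
\]
for $m\mid N$; see \cite{GSWZ,Wag}. Indeed, two components $\Phi_m=0$ and $\Phi_{m'}=0$ meet only when $m'/m$ is a power of a prime $p$, and then in characteristic $p$. There the two algebras are identified by relative Frobenius, and they glue by \cite[IX, 4.7]{SGA1}. The resulting maps $\Fr_m\colon R\to H_J(R)/\Phi_m$ satisfy
\begin{equation}\label{frobeq}
\Fr_{pm}(f)\equiv\Fr_m(f)^p\mod(p,\Phi_m).
\end{equation}

\begin{definition}
Let $U$ be smooth and $U\to S$ unramified. Locally $U$ is closed in an \'etale $S$-scheme $\Spec R$. The completions of these along $U$ glue to a formal scheme $S_U$. Define $H_J(S_U)$ by completing $H_J(R)$ along the closed set which is the preimage of $U$ on each component $\Phi_m=0$.
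\end{definition}

Replacing $U$ by \'etale $U$-schemes makes $H(S_U)$ a flat system of sheaves of rings on $U_{\text{\'et}}$. Modulo $\Phi_m$ it is free over $\sO_{S_U}[\zeta_m]$, on monomials representing $L/m$. It is functorial for homomorphisms of tori and compatible maps of the schemes $U$. Each $\lambda\in L^\vee$ gives an automorphism $\gamma_\lambda$ with $\gamma_\lambda\bx^a=q^{\lambda(a)}\bx^a$, fixing the image of every $\Fr_m$.

For coordinates $w_1,\dots,w_r$ on $\bG_m^r$, put $(\bw_i)_l=\prod_{0\le j<l}(\bw_i-q^j)$, and let $\fk_l$ be the ideal generated by the $(\bw_i)_l$. At each level these ideals are cofinal with the powers of an ideal of definition, so
\begin{equation}\label{newtoneq}
H_J((S\times\bG_m^r)_{U\times1})=\varprojlim_l H_J(S_U)[\bw]/\fk_l.
\end{equation}

A \emph{symplectic torus} $T=\Spec\Z'[\Gamma]$ has coordinates $x_1,y_1,\dots,x_d,y_d$, forming a symplectic basis of $\Gamma$ with $\la y_i,x_i\ra=1$. We write $K_2$ additively and set
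\[
\kappa_T=\sum\{x_i,y_i\},\qquad \omega_T=\sum\dlog x_i\wedge\dlog y_i.
\]
Our sign for $\omega_T^{-1}$ makes the Poisson bracket of $y_i$ with $x_i$ equal to $x_iy_i$. Interchanging the $x_i$ and $y_i$ gives the opposite torus $\bar T$.

\begin{lemma}\label{torus}
The product $\bx^a\star\bx^b=q^{\la a,b\ra/2}\bx^{a+b}$ extends to an associative product on $H(T_U)$, functorially for maps preserving the pairings. In the resulting algebra $\sA(T_U)$, conjugation by $\bx^b$ is $\gamma_{\la b,-\ra}$, and the image of $\Fr_m$ is central modulo $\Phi_m$.
\end{lemma}
\begin{proof}
Multiplication on $T$ gives a coaction $H(T_U)\to H((T\times T)_{U\times1})$ with $\bx^a\mapsto\bx^a\bw^a$. The bicharacter $\bw^a\ten\bw^b\mapsto q^{\la a,b\ra/2}\in H_J$ kills $\fk_l$ in either variable for $l\ge kN$, since any $N$ consecutive factors $q^{c/2}-q^j$ include a multiple of $q^N-1$. By \eqref{newtoneq} it extends to the completions. Define $f\star g$ by applying the coaction to $f$ and $g$, multiplying the first factors and pairing the second. A twist by a bicharacter is associative, and the formula for conjugation is immediate. Finally, the coaction is trivial on the image of $\Fr_m$ modulo the elements $\bw^{ma}-1$, and modulo $\Phi_m$ the bicharacter kills the ideal they generate.
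\end{proof}

Thus $\sA(T_U)/\Phi_m$ is a base change of the usual quantum torus at $\zeta_m$. Away from $m$ it is Azumaya, being the tensor product of the symbol algebras $(x_i,y_i)_{\zeta_m}$.

\subsection{Simple modules}

\begin{definition}
A \emph{Lagrangian along $U$} is a formally smooth closed formal subscheme $\Lambda\subset T_U$ of relative dimension $d$, containing $U$, on which $\omega_T$ vanishes. A \emph{simple module} on $\Lambda$ is a flat system $M$ of $\sA(T_U)$-modules such that $\Fr_m$ makes $M/\Phi_m$ a locally free $\sO_\Lambda[\zeta_m]$-module of rank $m^d$, for every $m$.
\end{definition}

\begin{definition}
A \emph{connection} on $S_U$ with \emph{curvature} $\sigma\in L\ten\sO(S_U)^\times$ is a flat system $E$ of invertible $H(S_U)$-modules with a semilinear action $\gamma$ of $L^\vee$, such that $\gamma_\lambda^m$ acts on $E/\Phi_m$ as $\Fr_m(\sigma(\lambda))$ for all $m$ and $\lambda$. Invariant sections are called horizontal. The \emph{symbol} of $\sigma=\sum a_i\ten\sigma_i$ is $\sum\{\chi^{a_i},\sigma_i\}$.
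\end{definition}

The graph of a curvature is Lagrangian in the symplectic torus with lattice $L\oplus L^\vee$, as we see by expanding $\gamma_\lambda\gamma_{\lambda'}=\gamma_{\lambda'}\gamma_\lambda$ to first order at $q=1$. A Lagrangian subspace is always transverse to some coordinate Lagrangian. So every Lagrangian is locally a graph, after some substitutions $(x_i,y_i)\mapsto(y_i,x_i^{-1})$, and these preserve $\kappa_T$.

\begin{lemma}\label{graph}
Simple modules on the graph of $\sigma$ are the same as connections with curvature $\sigma$.
\end{lemma}
\begin{proof}
A simple module $M$ restricts to $B=H(S_U)\rtimes L^\vee\subset\sA(T_U)$. At a geometric point of $\Spec H_J(S_U)$, the order $m_0$ of $q$ is invertible. The group $L^\vee/m_0$ permutes simply transitively the points with the same image in $\Spec\sO_{S_U}[\zeta_{m_0}]$, so the fibre of $M$ at our point has dimension $1$. Thus $M_J$ is locally cyclic. Comparing ranks modulo each $\Phi_m$, and using d\'evissage, shows that it is invertible. The curvature is $\sigma$ because $(\bx^\lambda)^m=\Fr_m(\chi^\lambda)$.

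Conversely, modulo $\Phi_m$ the map $B\to\sA(T_U)$ is a flat base change on centres, which is an isomorphism on the graph. Hence $E\to\sA(T_U)\ten^{\mathbf L}_BE$ is an isomorphism for any connection $E$ with curvature $\sigma$, by d\'evissage. This gives the inverse construction.
\end{proof}

Base change of algebras defines external products $M_1\boxtimes M_2$, and restriction along unramified maps $U'\to U$ of smooth schemes. By the proof of Lemma \ref{graph} these are locally the evident operations on connections, so they preserve simple modules.

Now let $\Gamma_0\subset\Gamma$ be a primitive isotropic sublattice, with basis $y'_1,\dots,y'_e$. Say that $\Lambda$ is \emph{transverse} to $\Gamma_0$ if $y'_j=1$ on $U$ and the $dy'_j$ are linearly independent on $\Lambda$ at every point of $U$. Taking symplectic orthogonals shows that $\Lambda'=\Lambda\cap\{y'=1\}$ then embeds as a Lagrangian along $U$ in the torus with lattice $\Gamma_0^\perp/\Gamma_0$.

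\begin{lemma}\label{reduction}
If $M$ is simple on $\Lambda$, and $\Lambda$ is transverse to $\Gamma_0$, then the \emph{reduction} $M_{\Gamma_0}=M/\sum(\by'_j-1)M$ is simple on $\Lambda'$.
\end{lemma}
\begin{proof}
The module $M/\Phi_m$ is maximal Cohen--Macaulay over the finite $\sO_\Lambda[\zeta_m]$-algebra generated by the $\by'_j$, and $\by'_j-1$ divides $\Fr_m(y'_j-1)$. Hence the $\by'_j-1$ form a regular sequence on it. The quotient is maximal Cohen--Macaulay over the regular ring $\sO_{\Lambda'}[\zeta_m]$, so is locally free. In characteristic $0$ the $m^e$ joint eigenspaces of the $\by'_j$ are permuted transitively, so the rank is $m^{d-e}$. The Koszul complex of the $\by'_j-1$ on $M_J$ therefore has flat homology concentrated in degree $0$ modulo each $\Phi_m$, and hence over $H_J$.
\end{proof}

Reduction can be performed in stages, and it commutes with external products and restriction. In each case the natural map is an isomorphism modulo every $\Phi_m$, by flat base change.

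Restricting a connection to a subtorus is a reduction. Using graphs and diagonals, we see that pullbacks of connections along homomorphisms of tori, and tensor products of connections, are composites of the operations above.

\begin{examples}\label{basic}
The trivial connection $H(S_U)$ has curvature $1$. Transforming it by a shear of $L\oplus L^\vee$ gives a \emph{Gaussian} connection with curvature $a\ten\chi^b+b\ten\chi^a$, for any $a,b\in L$.

On $\bG_m\setminus\{1\}$, the \emph{dilogarithm} connection $\bD$ has a generator $e$ with $\gamma e=(1-\bx)e$. Its curvature is $x\ten(1-x)$, since $\prod_{j<m}(1-\zeta_m^j\bx)=1-\bx^m$.

Call a connection \emph{basic} if it is a tensor product of Gaussians and of pullbacks of $\bD^{\pm1}$ along characters. Its curvature then has symbol $0$, by antisymmetry and the Steinberg relation.
\end{examples}

\subsection{Normalisation at roots of unity}\label{normsn}

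A simple module can be twisted by local systems without changing its Lagrangian. We now give a condition which removes this freedom.

Fix $\zeta\in\C$ of order $m$, and put $q=\zeta e^\hbar$ and $h=m^2\hbar$. Let $\sO^{an}$ be the sheaf on $U(\C)$ of functions on its analytic formal neighbourhood in $T$. Let $\sW$ be $\sO^{an}\brh$ with the Moyal product for which $[\log\chi^a,\log\chi^b]=h\la a,b\ra$. The analytic completion of $\sA(T_U)$ at $\zeta$ is
\[
\sA_\zeta=\bigoplus_{a\in\Gamma/m}\sO^{an}\brh\,\bx^a,\qquad\bx^{ma}=\chi^a.
\]
For a local choice of logarithms, the elements $u_a=\bx^a\chi^{-a/m}$ commute with $\sW$, and satisfy $u_a\star u_b=\zeta^{\la a,b\ra/2}u_{a+b}$ and $u_{ma}=1$. They span a local system $\sE$ of matrix algebras, with $\sA_\zeta=\sE\ten\sW$.

We split $\sE$ by a higher rank version of Deligne's line bundle \cite{Del91}. Let $u_a\mapsto\rho(a)$ be the irreducible representation of these relations. Choose even integers $c=c(\zeta)$ with $\zeta^c=e^{2\pi i/m}$ and $c(\zeta^{-1})=-c(\zeta)$. Write $T(\C)=\Gamma_\C/2\pi i\Gamma$, with $\chi^a(v)=e^{\la v,a\ra}$. Let $\sV$ be the bundle of functions $\varphi$ on $\Gamma_\C$, with values in $\rho$, satisfying
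\[
\varphi(v+2\pi ib)=e^{-c\la b,v\ra/2m}\rho(cb)\varphi(v)\qquad(b\in\Gamma).
\]
These factors form a cocycle because $\rho(cb)\rho(cb')=e^{\pi ic\la b,b'\ra/m}\rho(cb+cb')$. The operators
\[
\nabla=d+\frac{c}{4\pi im}\la v,dv\ra,\qquad \bx^a=e^{\la v,a\ra/m}\rho(a)
\]
preserve the transformation law, and $\sE$ acts horizontally. The $2$-form $\nabla^2$ is a multiple of $\omega_T$. So for isotropic $U$, the flat sections form a local system $\sV_U$ of irreducible $\sE$-modules. This construction is compatible with products and with automorphisms of $\Gamma$. It is unchanged on replacing $(\la\,,\ra,\zeta)$ by $(-\la\,,\ra,\zeta^{-1})$. We will also use:

\begin{itemize}
\item[$(*)$] On the subtorus $y_1=\dots=y_d=1$, with $\log y_i=0$, the line in $\sV$ fixed by the $u_{y_i}$ is a trivial local system.
\end{itemize}
This holds because the connection form vanishes there, and the relevant factors $\rho(cb)$ fix that line.

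Let $M$ be simple on $\Lambda$. Its analytic completion is $M_\zeta=\sV_U\ten M'$, for a $\sW$-module $M'$ deforming a line bundle on $\Lambda$. Choose linear coordinates $(\xi,\eta)$ on $\Gamma_\C$ with $[\eta_i,\xi_j]=h\delta_{ij}$ and the other brackets zero. On the Zariski open subset of $U(\C)$ where $\xi$ gives coordinates on $\Lambda$, we can write $\Lambda$ locally as $\eta=\pd\Psi/\pd\xi$. The operators $h^{-1}(\eta_i-\pd\Psi/\pd\xi_i)$ do not depend on the branches chosen. They define an ordinary flat connection on the invertible $\sO_\Lambda^{an}\brh$-module $M'$.

\begin{definition}
A \emph{volume form} is an algebraic generator $\nu$ of $\Omega^d_\Lambda|_U$. The \emph{defect} $\delta_\zeta(M,\nu)$ is the product of the monodromy character of this flat connection with that of $(\nu/d\xi)^{1/2}$, where $d\xi=d\xi_1\wedge\dots\wedge d\xi_d$. Say that $M$ is \emph{$\nu$-normalised} if the defect is trivial for every $\zeta$ of odd order, and \emph{admissible} if it is $\nu$-normalised for some $\nu$.
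\end{definition}

At $\zeta=1$ this is modelled on the half-density normalisation of \cite{DS}.

\begin{lemma}\label{defect}
The defect is independent of $(\xi,\eta)$, so defines a class in $\mathrm{H}^1(U(\C),\C\brh^\times)$. It is multiplicative in external products and compatible with restriction. For a reduction, $\delta_\zeta(M_{\Gamma_0},\nu')=\delta_\zeta(M,\nu)$ when $\nu=\nu'\wedge\bigwedge_j\dlog y'_j$.
\end{lemma}
\begin{proof}
A local flat generator identifies $M'$ with the module of expressions $a(\xi,\hbar)e^{\Psi/h}$, on which $\eta$ acts as $h\pd/\pd\xi$. We use the stationary phase expansion \cite[\S7.7]{Hor} as a formal operation. Up to a constant, it sends the integral of $e^{\Psi/h}$ over some variables, with Hessian determinant $D\ne0$, to $D^{-1/2}(1+O(\hbar))e^{\Psi_{\mathrm{crit}}/h}$. The coefficients of the series are polynomials in $D^{-1}$ and the derivatives of $\Psi$ of order at least $2$. They are therefore single-valued, even when $\Psi$ is not.

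Linear changes of $\xi$ and shears of $\eta$ do not affect flat sections. Any two polarisations are transverse to a generic third, so it remains to treat $(\xi,\eta)\mapsto(\eta,-\xi)$. The formal Fourier transform intertwines the two descriptions of $M'$. It changes the monodromy by that of $D^{1/2}$, and this cancels because $d\eta=D\,d\xi$ on $\Lambda$. The open sets for varying $(\xi,\eta)$ cover $U(\C)$, and the characters glue by van Kampen's theorem.

The statements on products and restriction are clear. For a reduction, split $\Gamma$ so that the $y'_j$ are part of a symplectic basis, and take $\eta'_j=\log y'_j$, vanishing on $U$. The operator $\by'_j-1=u_{y'_j}e^{\eta'_j/m}-1$ is invertible where $u_{y'_j}\neq1$, and is a unit multiple of $\eta'_j$ where $u_{y'_j}=1$. By $(*)$, reduction thus replaces $M'$ with $M'/\sum\eta'_jM'$. Near any point, $\Lambda$ is a graph over coordinates $(\xi,\xi')$ adapted to the splitting, with $\xi'_j$ equal to $\log x'_j$ or $\log x'_jy'_j$. Formal integration over $\xi'$ identifies the quotient with the module of expressions $ae^{\Psi_{\mathrm{crit}}/h}$. The factor $D^{1/2}$ cancels again, since $d\xi\wedge d\eta'=D\,d\xi\wedge d\xi'$.
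\end{proof}

Consequently admissible connections are closed under pullback, tensor product and inverse, once we note that the trivial connection is admissible by $(*)$. Multiplying $\nu$ by a unit $u$ has the same effect on defects as tensoring $M$ with the sign local system of the \'etale cover $U(\sqrt u)$. So an admissible module can be twisted to be normalised for any given volume form.

\begin{lemma}\label{basicadm}
Basic connections are admissible.
\end{lemma}
\begin{proof}
Gaussians are transforms of the trivial connection, so we need only consider $\bD=\sA/\sA(\bx+\by-1)$. Take $\nu=dx/xy$. The fundamental group of $U(\C)$ is generated by loops around $x=0$ and $y=0$. The symmetry $(\bx,\by,q)\mapsto(\by,\bx,q^{-1})$ interchanges them, so it suffices to work on $0<|x|<1$. There $(\nu/\dlog x)^{1/2}$ is single-valued.

Take $\xi=\log x$, $\Psi=-\mathrm{Li}_2(x)$ and $b=\exp((\Psi(\xi+h/m)-\Psi(\xi))/h)$. Then $b\equiv(1-\bx^m)^{1/m}\bmod\hbar$. So in the expansion $\log(b/(1-\bx))=\sum_{j\ge1}b_j\bx^j$, the coefficient $b_j$ is divisible by $\hbar$ whenever $m\mid j$. Hence
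\[
g=\exp\Big(\sum_j\frac{b_j\bx^j}{q^j-1}\Big)
\]
is a power series in $\hbar$ with coefficients holomorphic on the disc. The generator $ge$ of $\bD_\zeta$ is killed by $\by-b$.

Let $\varphi\ne0$ be a flat section of $\sV_U$ fixed by $u_y$. The homotopy $y=(1-x)^t$ moves the loop around $x=0$ into $\{y=1\}$, and sweeps out area $\oint\log(1-x)\dlog x=0$. So $\varphi$ is single-valued, by $(*)$. The generator $\varphi\ten e^{\Psi/h}$ of $\sV_U\ten\sW/\sW(\eta-\pd\Psi/\pd\xi)$ is also killed by $\by-b$. The two modules are therefore isomorphic, and the defect is trivial.
\end{proof}

\section{Quantisation of $K_2$-Lagrangians}\label{lagsn}

\subsection{Connections with small curvature}

The next lemma is an analogue of Cartier descent, in which the curvature conditions for the various $m$ together supply $q$-divided powers.

\begin{lemma}\label{cartier}
Let $E$ be a connection on $(S\times\bG_m^r)_{U\times1}$, with a horizontal trivialisation of its restriction to $w=1$. Suppose that its curvature is $1$ modulo $(w_1-1,\dots,w_r-1)^k$, with $k>rl$. Then there is a unique isomorphism
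\[
E/\fk_l\cong H(S_U)[\bw]/\fk_l
\]
under which the value of a section $e$ at $\bw=q^j$ is $(\gamma^je)|_{\bw=1}$, for all $j\in[0,l)^r$. Here $\gamma^j=\prod\gamma_i^{j_i}$, with $\gamma_i$ the shift in $\bw_i$.

In particular, if the curvature is $1$ then the trivialisation extends uniquely to a horizontal generator of $E$.
\end{lemma}
\begin{proof}
Work on an affine open and pass to the limit over levels. By Newton interpolation, the unique polynomial of degree $<l$ in each variable with the required values is
\[
\sum_{j\in[0,l)^r}\Big(\prod_i(\gamma_i)_{j_i}\,e\Big)\Big|_{\bw=1}\ \prod_i\frac{(\bw_i)_{j_i}}{(q^{j_i})_{j_i}}.
\]
Up to a unit, the denominator is $\prod_m\Phi_m^{n_m}$, where $n_m=\sum_i\lfloor j_i/m\rfloor<k$. We show that the numerator is divisible by each $\Phi_m^{n_m}$.

Let $\fm=(\bw_1^m-1,\dots,\bw_r^m-1)$, and filter $E$ by $W_c=\sum_{ka+b\ge c}\Phi_m^a\fm^bE$. Each $\gamma_i$ fixes the generators of $\fm$ modulo $\Phi_m$, so preserves the filtration. The hypothesis gives $(\gamma_i^m-1)E\subset\Phi_mE+\fm^kE=W_k$. The product rule then gives $(\gamma_i^m-1)W_c\subset W_{c+k-1}$. A block of $m$ consecutive factors $\gamma_i-q^a$ is congruent to $\gamma_i^m-1$ modulo $\Phi_m$, so it also raises the filtration by $k-1$. Our operator contains $n_m$ such blocks, so takes values in $W_{n_m(k-1)}$. Setting $\bw=1$ kills $\fm$, leaving a multiple of $\Phi_m^a$ with $ka\ge n_m(k-1)$. As $n_m<k$, this forces $a\ge n_m$.

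We obtain a linear map $E/\fk_l\to H(S_U)[\bw]/\fk_l$ of invertible modules at each level. It is an isomorphism on the loci $\bw=q^j$, which cover the spectrum. For the last statement, take the limit in $l$; the generator obtained has all its values equal to $1$, so is horizontal.
\end{proof}

\subsection{Uniqueness}

From now on $O$ is a domain \'etale over $\Z'$. For a smooth $O$-scheme $U$, write $W(U)$ for its image in $\Spec O$. Applying \S\ref{torisn} to the trivial torus gives a system $H(W(U))$, which maps to the centre of $\sA(T_U)$.

Given $\Lambda$, call $U$ \emph{small} if $\Lambda$ is a graph over $S_U$, if $U$ is closed in an affine \'etale $S$-scheme, and if the coordinates of $S$ split as $(s',s'')$ with $s'$ \'etale on $U$. Small opens form a basis.

\begin{proposition}\label{uniqueprop}
Let $U$ be small, with geometrically integral fibres over $W=W(U)$, and let $M$ be $\nu$-normalised. Then $\cL\mapsto\cL\ten_{H(W)}M$ is an equivalence from the groupoid of systems of invertible $H(W)$-modules to the groupoid of $\nu$-normalised simple modules on $\Lambda$.
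\end{proposition}
\begin{proof}
Let $M_1$ be another normalised module. The connection $E=M_1\ten M^{-1}$ has curvature $1$. Apply Lemma \ref{cartier} to $\mathrm{pr}_2^*E\ten\mathrm{pr}_1^*E^{-1}$ on $(S\times S)_U$, with $w$ the ratio of the two sets of coordinates. We get a horizontal isomorphism $\eps\colon\mathrm{pr}_1^*E\to\mathrm{pr}_2^*E$ extending the identity. By uniqueness, it satisfies the cocycle condition and commutes with isomorphisms of connections. We will show that $\eps$ gives descent data to $H(W)$, which proves both essential surjectivity and full faithfulness.

Since the defects agree, $M_\zeta\cong M_{1,\zeta}$ for each $\zeta$, so $E_\zeta$ has a horizontal analytic generator $\phi$. We have
\begin{equation}\label{epseq}
\eps=\mathrm{pr}_2^*\phi/\mathrm{pr}_1^*\phi.
\end{equation}
Indeed the ratio of the two sides is invariant under the $\gamma_\lambda^m$, so is locally constant. It is $1$ on $\bw=1$, and $\gamma$ permutes the branches of $\bw^m=1$ transitively.

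\emph{Reduction to the case $S_U=U$.} Let $A=H_J(U)$, formed with the coordinates $s'$. The ring $H_J(S_U)$ is the completion of $A[\bs''^{\pm1}]$ along the set given on $\Phi_m=0$ by $\bs^m=\Fr_m(s|_U)$, for $s$ running through $s''$. By \eqref{frobeq}, the monic polynomials $(\bs^m-\Fr_m(s|_U))^{N/m}$, for $m\mid N$, agree at all points where two components meet. These points have characteristic dividing $N$. So after raising the polynomials to a high power of $N$, they are the reductions of one monic polynomial $F_s\in A[\bs]$. Thus $H_J(S_U)$ is the limit over $i$ of the finite free $A$-algebras $A[\bs'']/(F_s^i)_s$. Restricting $\eps$ to $\bw'=1$ gives compatible descent data on these, so $E$ descends to $A$. As $\eps$ is horizontal, $E$ is the pullback of a connection on $U$ with curvature $1$. By \eqref{epseq}, $\phi$ descends too.

\emph{Algebraicity.} Now let $S_U=U$. After inverting $m$, the module $E/\Phi_m^k$ is a vector bundle on the finite \'etale cover $\tilde U=\Spec(H(U)/\Phi_m)[1/m]$ of $U[1/m]$, and $\eps$ gives it a stratification. The underlying ordinary connection therefore has zero $p$-curvature for all $p\nmid30m$. By Katz's theorem \cite[Theorem 13.0]{Katz}, a connection which is nilpotent modulo almost all primes has regular singularities. Single-valued flat sections of such a connection are algebraic \cite[II, 5.9]{Del70}. By \eqref{epseq}, $\phi$ is flat, so it is algebraic over $\C$ modulo each power of $\hbar$.

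\emph{Integrality.} Let $B=H_J(U\times_WU)$, and let $\hat B$ be its completion along the preimage of the diagonal. Then $\eps$ is defined over $\hat B$, and by \eqref{epseq} and algebraicity it is also defined over $B\ten_\Z\C$. Now $B$ is a successive extension of finite free $\sO(U\times_WU)$-modules, and $\hat B$ is the corresponding extension of their completions. The fibres of $U\times_WU\to W$ are integral and meet the diagonal. Hence $B\to\hat B$ is injective, and remains so modulo every prime. So $\hat B/B$ is torsion-free, as is its tensor product with any invertible $B$-module. It follows that $\eps$, and likewise its inverse, is defined over $B$.

Faithfully flat descent along $H_J(W)\to H_J(U)$ now gives $E=\cL\ten H(U)$. The sections of $\cL$ are horizontal, because $\eps$ is invariant under the shifts in each factor separately.
\end{proof}

\subsection{Symbols}

For $1-ab$ invertible, the Dennis--Stein symbols $\la a,b\ra\in K_2$ satisfy
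\begin{equation}\label{DSeq}
\la a,b\ra=-\la b,a\ra,\quad\la a,b\ra+\la a,c\ra=\la a,b+c-abc\ra,\quad\la a,bc\ra=\la ab,c\ra+\la ac,b\ra,
\end{equation}
and $\la a,b\ra=\{1-ab,b\}$ when $b$ is a unit. For a nilpotent ideal $\fn\subset A$, the symbols $\la n,b\ra$ with $n\in\fn$ generate $\ker(K_2(A)\to K_2(A/\fn))$. See \cite[III.5.11 and III.5.11.1]{Wei}.

\begin{lemma}\label{symbols}
Let $A$ be a commutative $\Z'$-algebra.
\begin{enumerate}
\item If $A$ is local, $K_2(A)$ is the quotient of $A^\times\ten A^\times$ by the elements $z\ten(1-z)$.
\item If $\fn^2=0$, then $\theta(n\ten db)=\la n,b\ra$ defines a surjection from $\fn\ten_A\Omega^1_A$ to $\ker(K_2(A)\to K_2(A/\fn))$, with $\theta(n\ten\dlog c)=\{c,1+n\}$.
\item If $\fn$ is nilpotent and the forms $\dlog c_i$ generate $\Omega^1_A$, every element of this kernel has the form $\sum\{c_i,u_i\}$ with $u_i\in1+\fn$.
\end{enumerate}
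\end{lemma}
\begin{proof}
Van der Kallen \cite{vdK} proved (1) for local rings whose residue field has more than six elements. This is our reason for inverting $3$ and $5$.

For (2), the relations \eqref{DSeq} give additivity in $n$ and the Leibniz rule in $b$. They also show that $\la n,nd\ra$ is additive in $d$ and killed by $2$, hence zero. So $\la n,b\ra+\la n,c\ra=\la n,b+c-nbc\ra+\la n,nbc\ra=\la n,b+c\ra$. Statement (3) follows by filtering $\fn$ by its powers.
\end{proof}

\subsection{Existence}

In the next two lemmas, $U$ is closed in an \'etale $S$-scheme $Y$, with ideal $I$. The first lemma removes auxiliary variables without any transversality hypothesis.

\begin{lemma}\label{eliminate}
Let $g\colon Y\to S'$ be a morphism to a torus, and use it to embed $S_U$ in $(S\times S')_U$. Let $E$ be an admissible connection on $(S\times S')_U$ with curvature $(\sigma,\sigma')$. Suppose that $\sigma'=1$ on a closed formal subscheme $Z\subset S_U$ containing $U$. Then Zariski locally on $U$ there is an admissible connection on $S_U$ whose curvature agrees with $\sigma$ on $Z$. If $E$ is basic, this curvature has symbol $0$.
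\end{lemma}
\begin{proof}
Fix $z\in U$. The ring $\sO_Y$ is locally generated by units. After adding coordinates to $S'$, on which $E$ does not depend, we may thus assume that $Y\to S\times S'$ is an immersion. Near $z$ it is defined by equations $f_j=1$ with invertible Jacobian in the $S'$ directions, where the $f_j$ are units of the local ring $A$ of $S\times S'$.

Let $G\subset A^\times$ be the smallest subgroup which contains $1/2$ and the coordinates, and which contains $1-u$ whenever $u\in G$ and $1-u$ is a unit. It contains $-1$, and hence any unit which is a sum of two of its elements. Among three elements of $G$, some pair has invertible sum, since $2a=(a+b)+(a+c)-(b+c)$. So every sum of elements of $G$ is a sum of at most two. Thus $G$ contains all integral Laurent polynomials which are units, and $G=A^\times$.

Choose a way of building the $f_j$ by these operations. For each step $u\mapsto1-u$ add a coordinate $s$ with equation $s^{-1}(1-u)=1$, and for $1/2$ add one with equation $s^{-1}(1-s)=1$. With $S'$ enlarged in this way, $Y$ is defined near $z$ by equations $g_j=1$, still with invertible Jacobian $D$ in the $S'$ directions. Each $g_j$ has the form $\chi^{a_j}$ or $\chi^{a_j}(1-\chi^{b_j})$.

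Now add Lagrange multipliers $\lambda_j$, equal to $1$ on $Y$. For each $j$, tensor $E$ with the Gaussians of curvature $\lambda_j\ten\chi^{a_j}+a_j\ten\lambda_j$ and $2c_j\,\lambda_j\ten\lambda_j$, where $c_j\in\{0,1\}$ is to be chosen. When $g_j$ has the second form, also tensor with $(\lambda_j\chi^{b_j})^*\bD\ten(\chi^{b_j})^*\bD^{-1}$. On $\lambda=1$ the curvature added is $\sum\lambda_j\ten g_j$, which is trivial on $Z$.

The logarithmic Jacobian at $z$ of the $(S',\lambda)$ components of the new curvature, in the $(S',\lambda)$ directions, has the form
\[
\begin{pmatrix}*&D^t\\ D&\mathrm{diag}(d_j+2c_j)\end{pmatrix}.
\]
Its determinant has degree at most $1$ in each $c_j$, and equals $\pm(\det D)^2\ne0$ at $c_j=-d_j/2$. It is therefore non-zero for some choice of $c_j\in\{0,1\}$. Near $z$ we can then reduce by the cocharacters of $S'$ and $\lambda$, using Lemmas \ref{reduction} and \ref{defect}. The locus where those curvature components are $1$ contains $Z$ and projects isomorphically to $S_U$. So the reduction is an admissible connection with the required curvature on $Z$. Its symbol is the restriction to this locus of the symbol before reduction, which gives the last statement.
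\end{proof}

\begin{lemma}\label{approx}
If the symbol of $\sigma\in L\ten\sO(S_U)^\times$ vanishes modulo $I^k$, then Zariski locally on $U$ there is an admissible connection whose curvature is congruent to $\sigma$ modulo $I^k$ and has symbol $0$.
\end{lemma}
\begin{proof}
Let $A$ be a local ring of $\sO_Y/I^k$, and let $\tilde L$ be the sum of $L$ and the free abelian group on symbols $[u]$ for $u\in A^\times$. By Lemma \ref{symbols}(1), in $\tilde L\ten A^\times$ we have
\[
\sigma=\sum n_j[z_j]\ten(1-z_j)+\sum a_i\ten u_i,
\]
where $n_j\in\Z$ and $\chi^{a_i}=1$ in $A$. Each $a_i\ten u_i$ is the value on $A$ of the Gaussian curvature $a_i\ten\chi^{[u_i]}+[u_i]\ten\chi^{a_i}$. Only finitely many generators $[u]$ occur. Lifting the corresponding units to $Y$ gives, locally, a map $g\colon Y\to S'$ and a basic connection on $(S\times S')_U$ with curvature $(\sigma,1)$ on $\Spec\sO_Y/I^k$. Apply Lemmas \ref{basicadm} and \ref{eliminate}.
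\end{proof}

The open sets in Lemma \ref{approx} depend on $k$. We can nevertheless pass to the limit when $U$ is cut out by a subtorus.

\begin{lemma}\label{limit}
Let $U'=\Spec R'$ be \'etale over $S$, and let $I=(w_1-1,\dots,w_r-1)$. Let $\tau$ be a tuple of units of $R'\llbracket w-1\rrbracket$, indexed by the coordinates of $S\times\bG_m^r$. Suppose that $\tau\equiv1\bmod I$ and that its symbol vanishes modulo every $I^k$. Then $\tau$ is the curvature of an admissible connection on $(S\times\bG_m^r)_{U'\times1}$.
\end{lemma}
\begin{proof}
For each $k$, Lemma \ref{approx} gives local connections with curvature $\tau$ modulo $I^k$. Their restrictions to $w=1$ have curvature $1$. Tensoring with the inverse pullbacks of these restrictions, we may assume them trivialised on $w=1$.

Apply Lemma \ref{cartier} to the ratio of two such connections. It shows that for $k>rl$ their quotients by $\fk_l$ are canonically and transitively isomorphic. These quotients thus glue to an invertible system $E_l$ over $H(S_{U'})[\bw]/\fk_l$ on the whole of $U'$. By uniqueness the gluing respects the shifts in $S$, and the shifts $\gamma_i\colon E_{l+1}\to E_l$ in $\bw$. By \eqref{newtoneq}, $\varprojlim E_l$ is a connection. Its curvature is $\tau$, since this can be checked modulo each $\fk_l$. Its restriction to $w=1$ is trivial, so it is admissible by Lemma \ref{defect}.
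\end{proof}

\begin{definition}
A Lagrangian $\Lambda$ along $U$, in which $U$ has ideal $I$, is a \emph{$K_2$-Lagrangian} if $U$ is covered by affine opens on each of which $\kappa_T$ vanishes in $K_2(\sO(\Lambda)/I^k)$ for all $k$.
\end{definition}

\begin{theorem}\label{existthm}
A $K_2$-Lagrangian with a volume form $\nu$ carries a $\nu$-normalised simple module, Zariski locally on $U$.
\end{theorem}
\begin{proof}
It suffices to find an admissible module. Take $U=\Spec R$ small, with $\Lambda$ the graph of $\sigma$, and take $t_1,\dots,t_r\in\sO(Y)$ forming a basis of $I/I^2$. The coordinates $s'$ give a retraction $S_U\to U$, so $B:=\sO(S_U)=R\llbracket t\rrbracket$. Dividing $\sigma$ by a curvature from Lemma \ref{approx}, we may assume that $\sigma\equiv1\bmod I^2$.

The ring $R'=R[s''^{\pm1}]$ is \'etale over $S$. Put $B'=R'\llbracket t\rrbracket$ and $w=1+t$, and write $I=(t)$ in $B'$ as well. There is a surjection $\pi\colon B'\to B$ preserving $s$ and $t$, with section the inclusion of $R\llbracket t\rrbracket$. Let $\fb=\ker\pi$. Lift $(\sigma,1)$ to a tuple $\tau\equiv1\bmod I^2$ on $B'$, indexed by the coordinates $(s,w)$. We will correct $\tau$ by elements of $1+\fb I$ so that its symbol vanishes modulo every power of $I$.

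Suppose the symbol vanishes modulo $I^l$, with $l\ge2$. By Lemma \ref{symbols}(2), modulo $I^{l+1}$ it is $\theta(\alpha)$ for some $\alpha\in I^l\ten\Omega^1$. Its image under $\pi$ is the symbol of $\sigma$, which is $0$. Subtracting from $\alpha$ the image of $\pi(\alpha)$ under the section, we may assume that $\pi(\alpha)=0$. Then $\alpha$ is a sum of terms $\beta n\ten db$ and $n\ten d\beta$, with $\beta\in\fb$ and $n=b't_{j_1}\cdots t_{j_l}$.

Both kinds of term have zero image in $K_2(B'/(\fb I^{l-1}+I^{l+1}))$. This is clear for the first. For the second, \eqref{DSeq} writes $\la\beta,n\ra$ as the sum of the symbols $\la\beta n/f,f\ra$ over the displayed factors $f$ of $n$, and each $\beta n/f$ lies in $\fb I^{l-1}$. By Lemma \ref{symbols}(3), we can therefore kill the symbol modulo $I^{l+1}$ by multiplying the entries of $\tau$ by elements of $1+\fb I^{l-1}$.

These corrections converge, and leave $\pi(\tau)=(\sigma,1)$ unchanged. Lemma \ref{limit} gives an admissible connection whose curvature is the limit. Restrict it to $U\subset\Spec R'$, and remove the variables $w$ by Lemma \ref{eliminate}, with $g=1+t$ and $Z=S_U$.
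\end{proof}

\section{Quantisation of $K_2$-symplectic schemes}\label{globalsn}

\subsection{Charts and kernels}

\begin{definition}
A \emph{$K_2$-symplectic scheme} is a smooth separated $O$-scheme $X$, with geometrically integral fibres of dimension $2n$, together with a section $\kappa$ of the Zariski sheaf $\mathcal K_2$ for which $\omega=\dlog\kappa$ is non-degenerate.
\end{definition}

Locally $\kappa$ is a sum of symbols. Adding symbols $\{u,1\}$, we can cover $X$ by affine opens $U=\Spec R$ with closed immersions $\iota\colon U\to T$ such that $\iota^*\kappa_T=\kappa$. Shrinking $U$, we may choose a symplectic frame $v_1,\dots,v_r,v'_1,\dots,v'_r$ of the orthogonal complement to the tangent bundle of $U$, so $d=n+r$.

\begin{lemma}\label{moser}
The map $\iota$ extends to a closed immersion $j\colon\Spf R\llbracket t_1,\dots,t_r\rrbracket\to T_U$, sending $\pd/\pd t_a$ to $v_a$ along $U$, such that $j^*\kappa_T=\iota^*\kappa_T$ in $K_2(R[t]/(t)^k)$ for all $k$.
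\end{lemma}
\begin{proof}
Work modulo $(t)^{k+1}$. Multiplying the pullbacks of $x_i$ and $y_i$ by $1+\alpha_i$ and $1+\beta_i$, with $\alpha_i,\beta_i\in(t)^k$, changes the pullback of $\kappa_T$ by
\[
\theta\Big(\sum_i\beta_i\ten\dlog x_i-\alpha_i\ten\dlog y_i+\beta_i\ten d\alpha_i\Big).
\]
For $k=1$, start from $\iota$ and take the $\alpha_i,\beta_i$ prescribed by the $v_a$. The first two terms sum to $0$, because the $v_a$ are orthogonal to $U$. The third gives $\sum c_{ab}t_a\ten dt_b$, with $c_{ab}$ symmetric because the $v_a$ span an isotropic subbundle. Its image under $\theta$ is $0$, since $2$ is invertible and $\la ct_a,t_b\ra+\la ct_b,t_a\ra=\la c,t_at_b\ra=0$.

For $k\ge2$ the third term vanishes. The first two give an arbitrary element of $(t)^k\ten\Omega^1$, because the map constructed so far is an immersion. By Lemma \ref{symbols}(2) we can thus remove the discrepancy at each order.
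\end{proof}

\begin{definition}
A \emph{chart} $\alpha$ consists of a non-empty $U_\alpha\to T_\alpha$ with a frame as above, and maps as in Lemma \ref{moser} for the two families $(v_a)$ and $(v'_a)$. Write $C_\alpha$ and $C'_\alpha$ for their images, with fibre coordinates $t$ and $t'$ over $U_\alpha$.
\end{definition}

The formal schemes $C_\alpha$ and $C'_\alpha$ meet transversely in $U_\alpha$. Over $U_{\alpha\beta}=U_\alpha\cap U_\beta$, set
\[
\Lambda_{\alpha\beta}=C_\alpha\times_XC'_\beta\subset(T_\alpha\times\bar T_\beta)_{U_{\alpha\beta}},\qquad\nu_{\alpha\beta}=\frac{\omega^n}{n!}\wedge dt\wedge dt',
\]
where $\omega^n/n!$ denotes the Pfaffian. By Lemma \ref{moser}, $\Lambda_{\alpha\beta}$ is a $K_2$-Lagrangian. A simple module on it is a bimodule over the algebras $\sA_\alpha$ and $\sA_\beta$ of the two tori.

Given simple modules $P$ on $\Lambda_{\alpha\beta}$ and $P'$ on $\Lambda_{\beta\gamma}$, restrict $P\boxtimes P'$ to $U_{\alpha\beta\gamma}$ and reduce by the lattice $\{(a,-a)\}$ of $\bar T_\beta\times T_\beta$. As $C'_\beta$ and $C_\beta$ are transverse, this gives a simple module $P\circ P'$ on $\Lambda_{\alpha\gamma}$. The induced volume form is $\pm\nu_{\alpha\gamma}$, since our frames are symplectic. So $\circ$ preserves normalised modules, by Lemma \ref{defect}.

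There is a natural bimodule map $P\ten P'\to P\circ P'$ with dense image. It is balanced for the monomials of $\sA_\beta$, so by continuity for $\sA_\beta(U_\beta)$. Modulo $\Phi_m$ it is balanced for the whole sheaf $\sA_\beta$, because the reduction is supported on the diagonal of $\bar T_\beta\times T_\beta$. Reduction in stages makes $\circ$ associative, compatibly with these maps.

\begin{proposition}\label{kernels}
There are $\nu_{\alpha\beta}$-normalised modules $P_{\alpha\beta}$ for all pairs of charts, with associative isomorphisms $\mu\colon P_{\alpha\beta}\circ P_{\beta\gamma}\to P_{\alpha\gamma}$. Any other such family is isomorphic to $\cL_\alpha\ten P_{\alpha\beta}\ten\cL_\beta^{-1}$, for invertible systems $\cL_\alpha$ over $H(W(U_\alpha))$.
\end{proposition}
\begin{proof}
The rings $H_J(O)\ten\Q$ are Artinian, so units lift along their transition maps and every invertible system over them is free. Let $G$ be the limit of their unit groups. For $W\subset\Spec O$ open, let $\Div(W)$ be the group of invertible systems over $H(W)$ with a rational trivialisation. Its elements are compatible Cartier divisors on the one-dimensional rings $H_J(W)$. These extend by zero, so $\Div$ is a flasque sheaf. The fibres of $X$ are irreducible, so $W(U\cap U')=W(U)\cap W(U')$. Hence $\sD(U)=\Div(W(U))$ is a flasque Zariski sheaf on $X$.

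Two normalised modules defined on non-empty opens of $U_{\alpha\beta}$ differ on a common small open by an invertible system $\cL$, by Proposition \ref{uniqueprop}. Call a rational trivialisation of $\cL$ a \emph{generic isomorphism}. These form a $G$-torsor, independent of the open chosen.

Fix one normalised module on some open. Normalised modules equipped with a generic isomorphism to it have no automorphisms, so form a sheaf on $U_{\alpha\beta}$. This sheaf is a $\sD$-torsor by Theorem \ref{existthm} and Proposition \ref{uniqueprop}. It thus has a global section $P_{\alpha\beta}$.

Choose generic isomorphisms $\mu$ from $P_{\alpha\beta}\circ P_{\beta\gamma}$ to $P_{\alpha\gamma}$. Their associators form a $G$-valued $3$-cocycle on the full simplex spanned by the charts, so we can rescale $\mu$ to be associative. The divisors of the maps $\mu$ then form a \v Cech $2$-cocycle in $\sD$. It is a coboundary, and twisting the $P_{\alpha\beta}$ accordingly makes every $\mu$ an isomorphism.

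Given two families, choose generic isomorphisms between them and rescale these to respect $\mu$. Their divisors form a $1$-cocycle in $\sD$, and a trivialisation of it gives the $\cL_\alpha$.
\end{proof}

We now write $\mu$ as multiplication. Let $\bar P_{\alpha\beta}$ be the quotient of $P_{\alpha\beta}/\Phi_m$ by the ideal $(t,t')$ of $\sO_{\Lambda_{\alpha\beta}}$, and let $\bar\sA_\alpha$ be the restriction of $\sA_\alpha/\Phi_m$ to $U_\alpha$.

\begin{lemma}\label{corner}
Modulo $\Phi_m$, multiplication is $\sO_X[\zeta_m]$-bilinear and descends to the $\bar P_{\alpha\beta}$. The kernel of $P_{\alpha\alpha}/\Phi_m\to\bar P_{\alpha\alpha}$ has cube zero. For any idempotent $e\in P_{\alpha\alpha}/\Phi_m$ we have $e(P_{\alpha\alpha}/\Phi_m)e\cong e\bar P_{\alpha\alpha}e$, which is finite locally free over $\sO_X[\zeta_m]$.

After inverting $m$, there are algebra isomorphisms $\bar P_{\alpha\alpha}\cong\bar\sA_\alpha$, and the $\bar P_{\alpha\beta}$ are Morita equivalences.
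\end{lemma}
\begin{proof}
The action of $\sO_X$ on $P_{\alpha\beta}/\Phi_m$ comes both from the left action of $\sO_{C_\alpha}$ and from the right action of $\sO_{C'_\beta}$. This gives bilinearity. The ideal $(t)\subset\sO_{C_\beta}$ is the image of the ideal of $C'_\beta$, which acts as zero on the right of $P_{\alpha\beta}/\Phi_m$. As multiplication is balanced, we get $P\cdot(tP)=0$, and similarly $(t'P)\cdot P=0$. Also $(tP)\cdot P\subset tP$ and $P\cdot(t'P)\subset t'P$. So $tP+t'P$ is an ideal with cube zero, and $e(tP+t'P)e=0$. The module $e\bar Pe$ is a summand of the finite locally free module $\bar P$.

Away from $m$, the algebras $\bar\sA_\alpha$ and $\bar\sA_\beta$ are Azumaya of degrees $m^{d_\alpha}$ and $m^{d_\beta}$. The bimodule $\bar P_{\alpha\beta}$ has rank $m^{d_\alpha+d_\beta}$, so is invertible. The multiplication maps are surjections of invertible bimodules, hence isomorphisms. In particular $\bar P_{\alpha\alpha}$ is the tensor product of $\bar\sA_\alpha$ with a line bundle, and multiplication trivialises that line bundle.
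\end{proof}

\subsection{Global quantisations}

As in \cite{Kon01}, an algebroid is a stack of linear categories which is locally non-empty and has any two objects locally isomorphic.

\begin{definition}\label{quantdef}
A \emph{Habiro quantisation} of $(X,\omega)$ is a system of $H_J(O)$-linear algebroids $\sQ_J$ on $X_{\text{\'et}}$, with morphism sheaves flat over $H_J$ and compatible equivalences $\sQ_{J'}/J\simeq\sQ_J$. It is equipped with isomorphisms $\Fr_m$ from $\sO_X[\zeta_m]$ to the centre of $\sQ/\Phi_m$, for all odd $m$, such that:
\begin{enumerate}
\item the morphism sheaves of $\sQ/\Phi_m$ are locally free of rank $m^{2n}$ over the centre;
\item $\Fr_{pm}(f)\equiv\Fr_m(f)^p$ modulo $(p,\Phi_m)$, for $f\in\sO_X$ and odd primes $p$;
\item modulo $(q-1)^2$, the commutator of two endomorphisms is $q-1$ times the Poisson bracket of their images in $\sO_X$.
\end{enumerate}
\end{definition}

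\begin{theorem}\label{mainthm}
Every $K_2$-symplectic scheme $(X,\kappa)$ has a Habiro quantisation $\sQ$, constructed canonically up to equivalence. For every odd $m$, the restriction of $\sQ/\Phi_m$ to $X[1/m][\zeta_m]$ is locally an Azumaya algebra of degree $m^n$. Its Brauer class is the norm residue symbol of $\kappa$, given by $\bigotimes_i(x_i,y_i)_{\zeta_m}$ wherever $\kappa=\sum\{x_i,y_i\}$.
\end{theorem}
\begin{proof}
Fix $J=((q^N-1)^k)$, and write $P_{\alpha\beta}$ for the level $J$ terms of the family from Proposition \ref{kernels}. For an idempotent $e\in P_{\alpha\alpha}$ put $E_m=eP_{\alpha\alpha}e/\Phi_m$. Take as objects over an \'etale $V\to X$ the pairs $(\alpha,e)$, where $V$ maps into $U_\alpha$ and $e\in P_{\alpha\alpha}(V)$ is an idempotent for which $E_m$ has rank $m^{2n}$ for all $m\mid N$. Take $eP_{\alpha\beta}e'$ as the morphisms from $(\beta,e')$ to $(\alpha,e)$, and let $\sQ_J$ be the associated stack. The morphism sheaves are summands of the $P_{\alpha\beta}$, so are flat.

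\emph{Local existence of objects.} Pass to the stalk at a geometric point, with strictly henselian local ring $R$ of residue characteristic $p\ge0$. Let $N_0$ be the largest divisor of $N$ invertible in $R$, and write $P=P_{\alpha\alpha}$. Then $P/(q^{N_0}-1)=\prod_{m\mid N_0}P/\Phi_m$. By Lemma \ref{corner}, the $m$th factor is a nilpotent extension of a product of matrix algebras of size $m^{n+r}$ over $R$. Choose an idempotent of rank $m^n$ in each, and lift it.

We extend this idempotent over the remaining factors $\Phi_m$ of $q^N-1$, one at a time. If $f$ is the product of the factors already treated, flatness gives
\[
P/f\Phi_m=P/f\times_{P/(f,\Phi_m)}P/\Phi_m.
\]
Idempotents lift along $P/\Phi_m\to P/(f,\Phi_m)$. Indeed, by Lemma \ref{corner} any element of $P/\Phi_m$ generates a finite commutative $R$-algebra, which becomes a product of local rings on adjoining a unit. Finally we lift through the nilpotent ideal $(q^N-1)P$.

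It remains to check the rank for $m=m_0p^a$ with $m_0\mid N_0$ and $a>0$. The ideal $(p,\Phi_{m_0})$ lies in the radical of $R[\zeta_m]$, and
\begin{equation}\label{rankeq}
E_m/(p,\Phi_{m_0})=E_{m_0}/p.
\end{equation}
By \eqref{frobeq}, the two actions of $R$ on this ring differ by the $a$th power of Frobenius, which is flat of degree $p^{2na}$ on $R/p$. So $E_m$ has rank $m_0^{2n}p^{2na}=m^{2n}$.

\emph{Local uniqueness of objects.} Take objects $(\alpha,e)$ and $(\beta,e')$ at the same stalk. For $m\mid N_0$ they have equal ranks in Morita equivalent matrix algebras, so they are isomorphic in the categories given by the $\bar P_{\alpha\beta}$. Lift these isomorphisms and their inverses to $u\in eP_{\alpha\beta}e'$ and $v\in e'P_{\beta\alpha}e$. Then $uv$ is a unit in $E_m$ for $m\mid N_0$, and hence for all $m\mid N$ by \eqref{rankeq}. By d\'evissage it is a unit in $ePe$. The same holds for $vu$, so $u$ is an isomorphism.

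Thus $\sQ_J$ is an algebroid. The reduction functors $\sQ_{J'}/J\to\sQ_J$ are fully faithful, so are equivalences.

\emph{The centre.} Lemma \ref{corner} gives a central action $\Fr_m$ of $\sO_X[\zeta_m]$. It satisfies (1) by construction, and (2) by \eqref{frobeq}. Away from $m$, the algebra $E_m$ is a corner of $\bar\sA_\alpha=\bigotimes(x_i,y_i)_{\zeta_m}$, so is Azumaya with the same class. This determines the global class, because the Brauer group of a regular scheme injects into that of its generic points. The centre of $E_m$ is finite and torsion-free over the normal ring $\sO_X[\zeta_m]$, and agrees with it generically, so equals it.

\emph{The bracket.} Work modulo $(q-1)^2$. For $f\in\sO(U_\alpha)$, choose a function $\tilde f$ on the formal neighbourhood of $U_\alpha$ in $T_\alpha$ which restricts to the pullback of $f$ on both $C_\alpha$ and $C'_\alpha$. Lift it to $\hat f\in\sA_\alpha$. On $P/(q-1)$ it acts as $f$ from either side. So $e\hat fe$ lifts $f$, and both $e\hat f-e\hat fe$ and $\hat ge-e\hat ge$ are divisible by $q-1$. Their product is zero, which says that $(e\hat fe)(e\hat ge)=e(\hat f\star\hat g)e$. The commutator is therefore $q-1$ times the restriction to $U_\alpha$ of the Poisson bracket of $\tilde f$ and $\tilde g$. Since $d\tilde f$ and $d\tilde g$ vanish on the symplectic complement to $U_\alpha$, this is the Poisson bracket of $f$ and $g$. Biderivations extend uniquely to \'etale $U_\alpha$-schemes, so (3) follows.

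Finally, we have used all charts, so the only choice made is that of the family $P_{\alpha\beta}$. Replacing it with $\cL_\alpha\ten P_{\alpha\beta}\ten\cL_\beta^{-1}$ gives an equivalent system of algebroids, by tensoring the objects $(\alpha,e)$ with $\cL_\alpha$.
\end{proof}

\begin{examples}
For $X=T$, the identity chart has the diagonal bimodule as its kernel, and $\sQ$ is the completed quantum torus. The theorem also applies to any smooth subscheme of $T$, with geometrically integral fibres, on which $\omega_T$ is non-degenerate. No cluster structure is needed.

Any smooth geometrically integral $K_2$-symplectic variety over a number field has a model as above, after inverting finitely many primes. This includes smooth symplectic loci of cluster varieties and of moduli of local systems on surfaces, with the $K_2$-classes discussed in \cite{FG,GK}, multiplied by an integer if necessary.
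\end{examples}

\begin{proposition}\label{lagprop}
Let $Y\subset X$ be closed and smooth over $O$, with geometrically integral fibres of dimension $n$. Suppose that $\kappa|_Y=0$ and that $\Omega^n_Y$ has a square root. Then there is a flat system of $\sQ$-modules whose reduction modulo each $\Phi_m$ is locally free of rank $m^n$ over $\sO_Y[\zeta_m]$.
\end{proposition}
\begin{proof}
For charts meeting $Y$, the formal scheme $C_\alpha\times_XY$ is a $K_2$-Lagrangian along $Y\cap U_\alpha$. Give it the volume forms $\vartheta^2\wedge dt$, for $\vartheta$ a local generator of the square root; normalisation does not depend on $\vartheta$. The proof of Proposition \ref{kernels}, with cocycles on $Y$ of one degree lower, gives normalised modules $M_\alpha$ and associative isomorphisms $P_{\alpha\beta}\circ M_\beta\cong M_\alpha$. Then $(\alpha,e)\mapsto eM_\alpha$ is a flat $\sQ$-module. As in Lemma \ref{corner}, $e$ kills $tM_\alpha$ modulo $\Phi_m$. So $eM_\alpha/\Phi_m$ is a summand of a locally free $\sO_Y[\zeta_m]$-module of rank $m^{n+r}$. Away from $m$ the idempotent $e$ has rank $m^n$ on that module, which determines the rank everywhere.
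\end{proof}

\subsection{Comparison with formal quantisations}

Putting $q=e^\hbar$ and taking analytic completions of the $P_{\alpha\beta}$ gives a deformation quantisation algebroid $\sQ^{an}$ on $X(\C)$. We recall Deligne's class \cite{Del95} in this setting. After inverting $\hbar$, choose local objects, derivations of their endomorphism rings extending $\hbar\pd_\hbar$, and compatible operators on the bimodules of morphisms. The failure of the Leibniz rule for composition is a \v Cech cocycle of constants. Multiplying it by $\hbar$ gives a class
\[
\mathrm{c}(\sQ^{an})\in\mathrm{H}^2(X(\C),\C(\!(\hbar)\!)),
\]
the obstruction to lifting $\hbar^2\pd_\hbar$. It is the analytic counterpart of the class $\hbar^2\pd\Delta/\pd\hbar$ in \cite{Pri}.

\begin{proposition}\label{periodprop}
The class $\mathrm c(\sQ^{an})$ is constant in $\hbar$.
\end{proposition}
\begin{proof}
A branch of the logarithm gives a derivation $\hbar\pd_\hbar+\frac12\sum(\xi_i\pd_{\xi_i}+\eta_i\pd_{\eta_i})$ of $\sW$, independent of the linear coordinates. Changing the branch alters it by $\hbar^{-1}\mathrm{ad}$ of an affine function. The compatible operators on $P_{\alpha\beta}^{an}[\hbar^{-1}]$, taken modulo $\C\hbar^{-1}$, thus form a torsor on $U_{\alpha\beta}(\C)$ under the constant sheaf $\C(\!(\hbar)\!)/\C\hbar^{-1}$.

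On a dense Zariski open subset, a local flat generator identifies the module with the expressions $ae^{\Psi/\hbar}$. On these, $\hbar\pd_\hbar+\frac12\sum\xi_i\pd_{\xi_i}$ is a compatible operator. Modulo $\C\hbar^{-1}$, it is characterised by multiplying the generator by $\hbar^{-1}$ times a function independent of $\hbar$. As $P_{\alpha\beta}$ is normalised, the generator is single-valued up to sign. So the torsor has trivial monodromy, and we choose a global section.

The failure of the Leibniz rule for $\mu$ is then a constant on each connected space $U_{\alpha\beta\gamma}(\C)$. These constants form a cocycle on the simplex of charts, so we can adjust the sections to make them vanish. Local representatives $D$ of the sections now satisfy the Leibniz rule up to $\C\hbar^{-1}$, and so do the operators $a\mapsto eD(a)e'$ on $eP^{an}_{\alpha\beta}e'$. These operators compute $\hbar^{-1}\mathrm c(\sQ^{an})$.
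\end{proof}

\begin{remarks}
In \cite[Proposition 2.17]{Pri}, a non-degenerate quantisation is determined by its first-order part together with the coefficients of $\hbar^j$, $j\ge2$, in its de Rham series, and the preferred lift is the one for which those coefficients vanish. Proposition \ref{periodprop} shows that our normalisation gives the corresponding vanishing for $\sQ^{an}$. We do not claim that Definition \ref{quantdef} alone characterises $\sQ$; it is the normalisation of \S\ref{normsn} which makes the construction canonical.

The \'etale topology enters through the choice of idempotents. An object of $\sQ/\Phi_m$ on a Zariski open would force the index of the norm residue symbol to divide $m^n$, whereas a chart only bounds that index by $m^{n+r}$.
\end{remarks}

\end{document}
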